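\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\teta}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\io}{\int_\Omega}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}

\begin{document}
\title[Large data in nonlinear thermoelasticity]{Global large-data existence results in
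multi-dimensional nonlinear thermoelasticity without viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thermodynamically consistent system of small-strain thermoelasticity, with
nonlinear adiabatic coupling and no viscosity, on the torus of dimension two or three.
We prove that smooth initial data of any size give rise to a unique global smooth solution
when the heat conductivity grows like $\teta^\mu$ with $\mu\geq1$. For the conductivity
$\kappa_0(1+\teta)^\mu$ the same holds for every $\mu>0$ in dimension two, and for
$\frac16<\mu\leq\frac12$ in dimension three. The exponents $0$ and $\frac16$ are the
energy-critical ones. Finally, for constant conductivity and data of finite energy and
entropy, we construct `entropic' solutions whose momentum balance contains no concentration
measure.
\end{abstract}
\maketitle

\section{\bf Introduction}
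\noindent
An elastic body warms up under compression, and temperature gradients in turn set it in
motion. Thermodynamics requires the adiabatic heat source to be proportional to the absolute
temperature. The resulting hyperbolic-parabolic system is therefore nonlinear even when the
stress is linear in strain and temperature. We ask whether, in more than one space dimension,
its smooth solutions exist for all times when the data are large.

The classical global theory concerns data close to equilibrium, see \cite{Slemrod,JR}. If the
stress is nonlinear in the strain, large solutions may break down already in one dimension
\cite{DH}. For a linear stress law, Bies and Cie\'slak \cite{BC} proved global regularity for
large data in one dimension, by adding the Fisher information of the temperature to a
higher-order mechanical energy. This functional was carried over to the two- and
three-dimensional torus in \cite{BCFLMT}, where it gives regular solutions that are global for
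small data and local for large data.

For large data in three dimensions, Cie\'slak, Muha and Trifunovi\'c \cite{CMT} constructed
weak solutions with defect measures, for both constant and temperature-dependent thermal
coefficients. In the constant case, the temperature in their momentum balance is a measure,
which may exceed the temperature appearing in the entropy inequality. More is known once
Kelvin--Voigt viscosity is added. Regular solutions then exist if the heat capacity grows with
the temperature \cite{PZ}, and generalized solutions were recently obtained in the prototypical
case \cite{Winkler}. To our knowledge, without viscosity there has been no global regularity
result for general large data in dimension $d\geq2$, for any choice of the conductivity.

Our starting point is the treatment of the heat equation in Rossi's work on thermoviscoplastic
damage \cite{Rossi}, which builds on \cite{FPR,RR}. There, a conductivity
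$\kappa(\teta)\sim\teta^\mu$ with $\mu>1$ is combined with tests by powers of $\teta$ in order
to control thermal expansion. When the heat equation cannot be passed to the limit, it is
replaced by an entropy inequality and a total energy inequality. We show that this strategy
works without viscosity, and that it can be pushed as far as smoothness.

\subsection{The thermoelastic system}
Let $\Omega=\R^d/\mathbb{Z}^d$ with $d\in\{2,3\}$. The displacement $u$ and the absolute
temperature $\teta>0$ are governed by
\begin{subequations}\label{PDE}
\begin{itemize}
\item[-] the momentum balance
\begin{equation}\label{mom}
\ddot u-\dv\big(\bbC E(u)-\teta\,\bbB\big)=0\qquad\text{in }\Omega\times(0,\infty),
\end{equation}
where $E(u)=\frac12(\nabla u+\nabla u^\top)$, and $\bbC$, $\bbB$ are the elasticity and thermal
stress tensors;
\item[-] the heat equation
\begin{equation}\label{heat}
\dot\teta-\dv\big(\kappa(\teta)\nabla\teta\big)=\teta\,q
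\qquad\text{in }\Omega\times(0,\infty),\qquad q:=-\bbB:E(\dot u).
\end{equation}
\end{itemize}
\end{subequations}
Density and heat capacity are normalized to one. We prescribe
$(u,\dot u,\teta)(0)=(u_0,u_1,\teta_0)$.

\subsection{Analytical challenges and method}
There are two main obstacles.
\begin{itemize}
\item[\textbf{(1):}] Energy and entropy bound $q$ only in $H^{-1}(\Omega)$. In \cite{Rossi} the
analogue of $\teta q$ is absorbed by viscous heating, which is absent here.
\item[\textbf{(2):}] Equation \eqref{mom} has no smoothing effect. An $L^2$-bound for $q$
requires control of $\io q\Delta\teta$, and $\Delta\teta$ depends nonlinearly on $q$.
\end{itemize}
For \textbf{(1)}, we test \eqref{heat} by functions of $\teta$ and by their time derivatives.
We then integrate the coupling term by parts, in space or in time, and use \eqref{mom}. For
\textbf{(2)}, we rewrite all second-order terms by means of the square root of a primitive of
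$\kappa$. One integral inequality (Lemma \ref{l:key}) then handles all of them. For
$\mu\leq\frac12$ we also use the Fisher information, as in \cite{BC,BCFLMT}. We give it a
weight depending on $\mu$ and add a mixed term, so that the leading cubic contributions cancel
in \eqref{identity} below.

Scaling indicates how much growth to expect. Drop the elastic stress and take
$\kappa=\teta^\mu$ on $\R^d$. The system is then invariant under
\[
(\dot u,\teta)(x,t)\mapsto
(\lambda^{1/2}\dot u,\lambda\teta)(\lambda^{1/2-\mu}x,\lambda^{1-\mu}t),
\]
and the energy is preserved exactly when $\mu$ equals
\[
\mu_d:=\tfrac12-\tfrac1d,\qquad\text{that is,}\quad \mu_2=0,\quad\mu_3=\tfrac16 .
\]

\subsection{Our results}
\underline{\textbf{Theorem \ref{th:1}}} gives global smooth solutions for arbitrary smooth data
and anisotropic materials. It applies to general conductivities of growth $\mu\geq1$. For
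$\kappa=\kappa_0(1+\teta)^\mu$ it reaches down to the critical exponent $\mu_d$, and includes
the square-root law $\mu=\frac12$. At $\mu=\mu_d$ it requires smallness of the energy only,
with no restriction on higher norms.

\underline{\textbf{Theorem \ref{th:2}}} concerns constant conductivity. It removes, in the
periodic setting, the temperature concentration measure from the solution concept of
\cite{CMT}.

We do not prove large-data regularity for constant conductivity. For $d=3$, our estimates also
leave out the ranges $0<\mu\leq\frac16$ and $\frac12<\mu<1$ when the data are large. Domains
with boundary are not treated.

\paragraph{\bf Plan of the paper.}
Section \ref{s:2} contains the assumptions, the solution concepts and the two theorems. Section
\ref{s:3} recalls local solvability and proves the integral inequality. The a priori estimates
are derived in Section \ref{s:4}, and the proofs are completed in Section \ref{s:5}.

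\begin{notation}
We write $\Omega_T=\Omega\times(0,T)$ and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Note
that $|\Omega|=1$. The symbol $D^j$ stands for the spatial derivatives of order $j$. We omit
the Lebesgue measure in integrals, and often the argument of functions of $\teta$. Unless
stated otherwise, the positive constants $c,C$ depend only on $d,\bbC,\bbB,\kappa$ and the
initial data.
\end{notation}

\section{\bf Setup and main results for the thermoelastic system}\label{s:2}

\subsection{Setup}
\paragraph{\emph{The material tensors}.}
Throughout, $\bbC$ is a constant, symmetric, positive definite operator on symmetric
$(d\times d)$-matrices, and $\bbB$ is a constant symmetric matrix. On the torus, Korn's
inequality reads $\|\nabla v\|_2^2\leq2\|E(v)\|_2^2$.

\paragraph{\emph{The heat conductivity}.}
We consider two classes of functions $\kappa\in C^\infty((0,\infty))$. In the first, there are
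$\mu\geq1$ and $\kappa_0,\kappa_1>0$ such that
\begin{equation}\label{k1}\tag{2.$\kappa_1$}
\kappa_0(1+\teta)^\mu\leq\kappa(\teta)\leq\kappa_1(1+\teta)^\mu,\qquad
|\kappa'(\teta)|\leq\kappa_1(1+\teta)^{\mu-1}\qquad\text{for all }\teta>0.
\end{equation}
Examples are $1+\teta$ and the radiative law $1+\teta^3$. The second class is
\begin{equation}\label{k2}\tag{2.$\kappa_2$}
\kappa(\teta)=\kappa_0(1+\teta)^\mu\qquad\text{with }\kappa_0>0,\quad 0\leq\mu<1.
\end{equation}
In both cases we set $K(\teta):=\int_0^\teta\kappa$.

\subsection{Energetics and smooth solutions}
\begin{definition}[Smooth solutions]
A \emph{global smooth solution} is a pair $(u,\teta)$ of class
$C^\infty(\Omega\times[0,\infty))$, with $\teta>0$, that satisfies \eqref{PDE} and the initial
conditions pointwise.
\end{definition}

Test \eqref{mom} by $\dot u$ and \eqref{heat} by $1$. The coupling terms cancel, which gives the
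\emph{total energy balance}
\begin{equation}\label{energy}
\calE(t):=\io\Big(\tfrac12|\dot u|^2+\tfrac12\bbC E(u):E(u)+\teta\Big)=\calE_0,
\end{equation}
where $\calE_0$ is the energy of the data. Dividing \eqref{heat} by $\teta$ gives the
\emph{entropy balance}
\begin{equation}\label{entropy}
\dot\ell=\dv(\kappa\nabla\ell)+\kappa|\nabla\ell|^2+q,\qquad\ell:=\log\teta.
\end{equation}
We will repeatedly use that, for scalar functions $\varphi$,
\begin{equation}\label{parts}
\io q\,\varphi=\io\dot u\cdot\bbB\nabla\varphi,\qquad
\Big|\io\dot q\,\varphi\Big|=\Big|\io\ddot u\cdot\bbB\nabla\varphi\Big|
\leq C\io\big(|D^2u|+|\nabla\teta|\big)|\nabla\varphi|.
\end{equation}
The inequality follows from \eqref{mom}, and its constant does not depend on the data.

\subsection{Entropic solutions}
Let now $\kappa\equiv\kappa_0$ and
\begin{equation}\label{data}
u_0\in H^1(\Omega;\R^d),\quad u_1\in L^2(\Omega;\R^d),\quad
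\teta_0>0\text{ a.e.},\quad\teta_0,\ \log\teta_0\in L^1(\Omega).
\end{equation}
The next definition adapts the formulation of \cite{FPR,RR,Rossi} to \eqref{PDE}.

\begin{definition}[Entropic solutions]\label{d:entropic}
A pair $(u,\teta)$ is an \emph{entropic solution} on $(0,T)$ if $\teta>0$ a.e., $u(0)=u_0$,
\begin{gather*}
u\in L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;L^2),\\
\teta\in L^\infty(0,T;L^1),\qquad\ell=\log\teta\in L^\infty(0,T;L^1)\cap L^2(0,T;H^1),
\end{gather*}
and the following hold:
\begin{itemize}
\item[-] the \emph{weak momentum balance}: for all $v\in C_c^\infty(\Omega\times[0,T);\R^d)$,
\begin{equation}\label{w-mom}
\iint_{\Omega_T}\Big(-\dot u\cdot\dot v+\big(\bbC E(u)-\teta\bbB\big):E(v)\Big)
=\io u_1\cdot v(0);
\end{equation}
\item[-] the \emph{entropy inequality}: for all
$0\leq\varphi\in C_c^\infty(\Omega\times[0,T))$,
\begin{equation}\label{w-ent}
\iint_{\Omega_T}\Big(\ell\dot\varphi+(\bbB\dot u-\kappa_0\nabla\ell)\cdot\nabla\varphi
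+\kappa_0|\nabla\ell|^2\varphi\Big)+\io\varphi(0)\log\teta_0\leq0;
\end{equation}
\item[-] the \emph{total energy inequality} $\calE(t)\leq\calE_0$ for a.a.\ $t\in(0,T)$.
\end{itemize}
\end{definition}
\noindent
The point is that the same integrable function $\teta$ enters \eqref{w-mom} and \eqref{w-ent}.

\subsection{Existence results}
\begin{theorem}\label{th:1}
Let $u_0,u_1,\teta_0$ be smooth on $\Omega$, with $\teta_0>0$. Assume one of the following:
\begin{enumerate}
\item[(i)] $d\in\{2,3\}$ and \eqref{k1} holds;
\item[(ii)] $d=2$ and \eqref{k2} holds with $\frac12<\mu<1$;
\item[(iii)] $d\in\{2,3\}$ and \eqref{k2} holds with $\mu_d<\mu\leq\frac12$;
\item[(iv)] $d\in\{2,3\}$, \eqref{k2} holds with $\mu=\mu_d$, and $\calE_0\leq\calE_*$, where
$\calE_*>0$ is a constant depending only on $d,\bbC,\bbB,\kappa_0$.
\end{enumerate}
Then \eqref{PDE} has a unique global smooth solution. Moreover,
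\begin{equation}\label{growth}
\|\nabla\dot u(t)\|_2+\|D^2u(t)\|_2\leq Ce^{Ct}\qquad\text{for all }t\geq0.
\end{equation}
\end{theorem}

\begin{theorem}\label{th:2}
Let $d\in\{2,3\}$, $\kappa\equiv\kappa_0>0$, and let $\bbB$ be invertible. For every $T>0$ and
all data as in \eqref{data}, system \eqref{PDE} has an entropic solution on $(0,T)$.
\end{theorem}

\section{\bf Local solvability and an integral inequality}\label{s:3}

\subsection{Local solutions}
In the variables $v=\dot u$ and $G=\bbC^{1/2}E(u)$, system \eqref{PDE} reads
\begin{gather*}
\dot v-\dv(\bbC^{1/2}G)=-\bbB\nabla\teta,\qquad\dot G-\bbC^{1/2}E(v)=0,\\
\dot\teta-\kappa\Delta\teta=\kappa'|\nabla\teta|^2-\teta\,\bbB:E(v).
\end{gather*}
This is a symmetric hyperbolic system coupled with a strictly parabolic equation, so the local
theory of \cite{VH} and \cite[Chap.~II]{Kaw} applies. That theory is written for $\R^d$, and
its energy method is the same on the torus. It gives the following statement.

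\begin{proposition}\label{p:local}
Let $s\geq6$ be an integer and $X_s:=H^{s+1}\times H^s\times H^s$. For data in $X_s$ with
$\min\teta_0>0$, system \eqref{PDE} has a unique maximal solution with
\[
(u,\dot u,\teta)\in C([0,T_*);X_s),\qquad
\teta\in L^2_{\mathrm{loc}}([0,T_*);H^{s+1}),\qquad\teta>0.
\]
If $T_*<\infty$, then $\|(u,\dot u,\teta)\|_{X_s}+\|1/\teta\|_\infty$ is unbounded on
$[0,T_*)$.
\end{proposition}
\noindent
This regularity justifies all the calculations in Section \ref{s:4}.

\subsection{The integral inequality}
The next lemma is an instance of the systematic integration by parts used to construct
first-order entropies for nonlinear diffusion, cf.\ \cite{JM}.

\begin{lemma}\label{l:key}
Let $f\in C^2(\Omega)$ be positive and set $g:=|\nabla f|^2/f$.
\begin{enumerate}
\item[(a)] For every $\lambda\in(-\frac13,1]$ there is $c_\lambda>0$, independent of $f$, with
\[
\io(\Delta f+g)(\Delta f+\lambda g)\geq c_\lambda\io\big(|\Delta f|^2+g^2\big).
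\]
\item[(b)] For every measurable $\sigma:\Omega\to[0,\frac13]$,
\[
\io(\Delta f+g)(\Delta f-\sigma g)\geq\frac12\io\Big(\frac13-\sigma\Big)g^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\nabla f/|\nabla f|$, with $n$ a fixed unit vector where $\nabla f=0$. Set
\[
y:=\Delta f-\tfrac13g,\qquad S:=\Delta f-D^2f\,n\cdot n.
\]
Since $\dv(g\nabla f)=g(3y-2S)$, we have $\io gS=\frac32\io gy$. The function $S$ is the trace
of $D^2f$ on $n^\perp$, a space of dimension at most two. Hence
$|D^2f|^2\geq(\Delta f-S)^2+\frac12S^2$, and
\[
0=\io\big(|D^2f|^2-|\Delta f|^2\big)\geq\io\big(\tfrac32S^2-2S\Delta f\big)
=\io\big(\tfrac32S^2-2Sy\big)-\io gy.
\]
As $\frac32S^2-2Sy\geq-\frac23y^2$, we obtain
\begin{equation}\label{basic}
\io gy\geq-\frac23\io y^2.
\end{equation}

For (b), put $\eps=\frac13-\sigma\in[0,\frac13]$. By \eqref{basic},
\[
\io(y+\tfrac43g)(y+\eps g)\geq\io\big(\tfrac19y^2+\eps gy+\tfrac43\eps g^2\big)
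\geq\io\big(\tfrac43\eps-\tfrac94\eps^2\big)g^2\geq\frac7{12}\io\eps g^2.
\]

For (a), put $\eps=\lambda+\frac13\in(0,\frac43]$. We may assume that $f$ is not constant and,
by homogeneity, that $\|g\|_2=1$. Let $\tau=\|y\|_2$. By \eqref{basic} and the Cauchy--Schwarz
inequality, the left-hand side in (a) is at least
\[
J(\tau):=\tau^2-(\tfrac43+\eps)\min\{\tau,\tfrac23\tau^2\}+\tfrac43\eps.
\]
For $\tau\geq\frac32$ we have $J(\tau)=(\tau-\frac43)(\tau-\eps)\geq\tau^2/81$. On
$[0,\frac32]$ the function $J$ is affine in $\tau^2$ and positive at both endpoints. Thus
$J(\tau)\geq c(1+\tau^2)$ with $c$ depending only on $\lambda$, which proves (a).
\end{proof}

\section{\bf A priori estimates}\label{s:4}
\noindent
Let $(u,\teta)$ be the solution from Proposition \ref{p:local}, and set
\[
\calW:=1+\frac12\sum_{j=1}^d\io\Big(|\partial_j\dot u|^2
+\bbC E(\partial_ju):E(\partial_ju)\Big).
\]
By Korn's inequality, $\|q\|_2^2+\|\nabla\dot u\|_2^2+\|D^2u\|_2^2\leq C\calW$ with $C$
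independent of the data. Testing \eqref{mom} by $-\Delta\dot u$ gives
\begin{equation}\label{Wdot}
\dot\calW=\io q\,\Delta\teta.
\end{equation}

\begin{proposition}\label{p:aprio}
In each of the cases \textup{(i)--(iv)} of Theorem \ref{th:1}, we have
$\calW(t)\leq Ce^{Ct}$ for all $t\in[0,T_*)$.
\end{proposition}

Steps 1--4 of the proof treat cases (i) and (ii). There we bound $\dot\calW$ in terms of
$\dot\teta$, and then estimate $\dot\teta$ by two tests of the heat equation. Steps 5--6 treat
cases (iii) and (iv).

Both parts use the same change of variable. For a constant $k_0\geq0$, to be chosen in each
case, let
\[
f:=\sqrt{k_0+K(\teta)},\qquad g:=\frac{|\nabla f|^2}{f},\qquad
\sigma:=\frac{f^2\kappa'}{\kappa^2}.
\]
Then $\Delta K=2f(\Delta f+g)$ and $\kappa'|\nabla\teta|^2=4\sigma fg$. Together with
\eqref{heat} and $\Delta K=\kappa\Delta\teta+\kappa'|\nabla\teta|^2$, this yields
\begin{equation}\label{change}
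\dot\teta=2f(\Delta f+g)+\teta q,\qquad
\Delta\teta=\frac{2f}{\kappa}\big(\Delta f+(1-2\sigma)g\big).
\end{equation}

We also record two consequences of \eqref{energy}. First, $\teta\leq2\calE_0$ on a set of
measure at least $\frac12$. Hence, for each nonnegative nondecreasing $C^1$-function $\phi$,
Poincar\'e's inequality gives
\begin{equation}\label{poinc}
\|\phi(\teta)\|_{H^1}\leq C_\phi\big(1+\|\nabla\phi(\teta)\|_2\big).
\end{equation}
Second, $\|\dot u\|_2\leq C$, so that interpolation gives
\begin{equation}\label{interp}
\begin{aligned}
&\|\dot u\|_{18/7}\leq\|\dot u\|_2^{2/3}\|\dot u\|_6^{1/3}\leq C\calW^{1/6},\\
&\|\dot u\|_{5/2}\leq C\|\dot u\|_2^{4/5}\|\dot u\|_{H^1}^{1/5}\leq C\calW^{1/10}
\qquad\text{if }d=2.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:aprio}]
\ \par\noindent
\textbf{Step 1: First a priori estimate.}
We claim that in cases (i) and (ii)
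\begin{equation}\label{first}
\dot\calW\leq C\big(\calW+\|\dot\teta\|_2^2\big).
\end{equation}

In case (i) take $k_0=1$, so that $f^2$ is comparable to $(1+\teta)^{1+\mu}$. Since $\mu\geq1$,
the functions $f/\kappa$, $\teta/f$ and $\sigma$ are bounded. By \eqref{change} and Lemma
\ref{l:key}(a) with $\lambda=1$,
\[
\|\Delta\teta\|_2\leq C\big(\|\Delta f\|_2+\|g\|_2\big)\leq C\|\Delta f+g\|_2
\leq C\big(\|\dot\teta\|_2+\|q\|_2\big).
\]
Now \eqref{first} follows from \eqref{Wdot}.

In case (ii) take $k_0=\kappa_0/(1+\mu)$. Then $(1+\mu)f^2=(1+\teta)\kappa$, and
$\lambda:=1-2\sigma=\frac{1-\mu}{1+\mu}$ is a constant in $(0,1)$. We write
$(1+\teta)q=\dot\teta+q-2f(\Delta f+g)$ and obtain
\[
q\Delta\teta=\frac4{1+\mu}(\Delta f+\lambda g)
\Big(\frac{\dot\teta+q}{2f}-(\Delta f+g)\Big).
\]
Since $f\geq\sqrt{k_0}$, Lemma \ref{l:key}(a) and Young's inequality give \eqref{first}.

\smallskip\noindent
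\textbf{Step 2: Second a priori estimate.}
Define
\[
P(\teta):=\int_0^\teta r\kappa(r)\,\mathrm{d}r,\qquad\Pi(\teta):=(1+\teta)^{\mu+2},\qquad
\calG:=\frac12\|\nabla K\|_2^2-\io qP.
\]
We test \eqref{heat} by $\partial_tK(\teta)=\kappa\dot\teta$. The right-hand side becomes
$\io q\,\partial_tP(\teta)$, and we move the time derivative onto $q$. Since
$|\nabla P|+|\nabla\teta|\leq C|\nabla\Pi|$, estimate \eqref{parts} yields
\begin{equation}\label{second}
\dot\calG+\io\kappa\,\dot\teta^2=-\io\dot q\,P\leq C\big(\calW+\|\nabla\Pi\|_2^2\big).
\end{equation}

\smallskip\noindent
\textbf{Step 3: Third a priori estimate.}
We test \eqref{heat} by $(\mu+4)(1+\teta)^{\mu+3}$ and use the first identity in
\eqref{parts}. This gives
\[
\ddt\io(1+\teta)^{\mu+4}+3c\|\nabla\Pi\|_2^2\leq C\io|\dot u|(1+\teta)^2|\nabla\Pi|
\leq c\|\nabla\Pi\|_2^2+CI,
\]
where $I:=\io\Pi^{4/(\mu+2)}|\dot u|^2$. By $\Pi\geq1$, H\"older's inequality and
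\eqref{interp},
\[
\begin{aligned}
I&\leq\|\Pi\|_6^{4/3}\|\dot u\|_{18/7}^2\leq C\|\Pi\|_{H^1}^{4/3}\calW^{1/3}
&&\text{in case (i)},\\
I&\leq\|\Pi\|_8^{8/5}\|\dot u\|_{5/2}^2\leq C\|\Pi\|_{H^1}^{8/5}\calW^{1/5}
&&\text{in case (ii)}.
\end{aligned}
\]
In both cases, Young's inequality and \eqref{poinc} lead to
\begin{equation}\label{third}
\ddt\io(1+\teta)^{\mu+4}+c\|\nabla\Pi\|_2^2\leq C\calW.
\end{equation}

\smallskip\noindent
\textbf{Step 4: Conclusion in cases (i) and (ii).}
We have $\teta\leq C(1+K)^\gamma$ with $\gamma=\frac1{1+\mu}<\frac23$. Using
$\nabla P=\teta\nabla K$, \eqref{parts}, \eqref{poinc} and \eqref{interp}, we get
\[
\Big|\io qP\Big|\leq C\|\nabla K\|_2\|\teta\|_9\|\dot u\|_{18/7}
\leq C\big(1+\|\nabla K\|_2\big)^{1+\gamma}\calW^{1/6}.
\]
Since $\frac{1+\gamma}2+\frac16<1$, it follows that
\begin{equation}\label{Glow}
\calG\geq-\delta\calW-C_\delta\qquad\text{for every }\delta>0.
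\end{equation}
Set $\calZ:=\calW+C_1\calG+C_2\io(1+\teta)^{\mu+4}+C_3$. If we choose first $C_1$ and then
$C_2$ large, \eqref{first}--\eqref{third} give $\dot\calZ\leq C\calW$. By \eqref{Glow} we can
choose $C_3$ such that $\calZ\geq\frac12\calW$. Gronwall's lemma proves the claim.

\smallskip\noindent
\textbf{Step 5: Fourth a priori estimate.}
We turn to cases (iii) and (iv). All constants in this step are independent of the initial
data. Take $k_0=0$ and set
\[
\rho:=\frac{K}{\teta\kappa},\qquad\xi:=\frac{\teta q}{2f},\qquad
\rho_\infty:=\frac1{1+\mu},\qquad\sigma_\infty:=\frac\mu{1+\mu}\leq\frac13.
\]
From \eqref{k2} we compute
\begin{equation}\label{explicit}
\sigma=\sigma_\infty\big(1-(1+\teta)^{-1-\mu}\big),\qquad
0\leq\rho-\rho_\infty=\frac{1-(1+\teta)^{-\mu}}{(1+\mu)\teta}\leq\frac1{1+\teta}.
\end{equation}
We introduce a constant $a$ and two functions $b$, $A$ of $\teta$ by
\[
a:=\frac{8\mu}{(1+\mu)(1+2\mu)},\qquad b:=4\rho-a,\qquad
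A(\teta):=\int_0^\teta\frac{b}{4\rho\kappa}.
\]
Then $b\geq\frac4{(1+\mu)(1+2\mu)}\geq1$ and $0<A'\leq1/\kappa$. Finally, let
\[
\calF:=\frac12\io\frac{|\nabla f|^2}{\kappa},\qquad
\calD:=\io\frac{|\nabla\teta|^2}{\kappa}.
\]
The functional $\calF$ is comparable to the Fisher information $\io|\nabla\teta|^2/\teta$.

Viewing $\kappa$ as a function of $f$, we have $\mathrm{d}\kappa/\mathrm{d}f=2\sigma\kappa/f$.
The first variation of $\calF$ with respect to $f$ is therefore
$-(\Delta f-\sigma g)/\kappa$. By \eqref{change}, $\dot\teta=2f(\Delta f+g+\xi)$ and
$\dot f=\kappa(\Delta f+g+\xi)$. Recalling \eqref{Wdot}, we obtain
\begin{align*}
\dot\calW&=\io4\rho\,\xi\big(\Delta f+(1-2\sigma)g\big),\\
\dot\calF&=-\io(\Delta f+g+\xi)(\Delta f-\sigma g),\\
\ddt\io qA&=\io b\,\xi(\Delta f+g+\xi)+\io\dot qA.
\end{align*}
Since $a+b=4\rho$, the terms $\xi\Delta f$ cancel in the combination
\begin{equation}\label{identity}
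\begin{aligned}
\ddt\Big(\calW+a\calF-\io qA\Big)&+\io b\,\xi^2+a\io(\Delta f+g)(\Delta f-\sigma g)\\
&=\io R\,\xi g-\io\dot qA,\qquad R:=a(1+\sigma)-8\rho\sigma.
\end{aligned}
\end{equation}

If $\mu=0$, then $a=0$ and $R=0$. Let $\mu>0$. The constant $a$ was chosen so that
$a(1+\sigma_\infty)=8\rho_\infty\sigma_\infty$. Thus \eqref{explicit} gives
\[
|R|\leq\frac{C}{1+\teta},\qquad
\frac13-\sigma\geq\frac{\sigma_\infty}{(1+\teta)^{1+\mu}},\qquad
\xi^2=\frac{\teta q^2}{4\rho\kappa}\leq C(1+\teta)^{1-\mu}q^2.
\]
Consequently,
\[
|R\,\xi g|\leq\frac a2\Big(\frac13-\sigma\Big)g^2+\frac{R^2\xi^2}{2a(\frac13-\sigma)}
\leq\frac a2\Big(\frac13-\sigma\Big)g^2+Cq^2.
\]
By Lemma \ref{l:key}(b), the term with $g^2$ is absorbed by the left-hand side of
\eqref{identity}. Moreover, \eqref{parts} and $|\nabla A|\leq|\nabla\teta|/\kappa$ give
$|\io\dot qA|\leq C(\calW+\calD)$. For every $\mu\in[0,\frac12]$ we have thus shown that
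\begin{equation}\label{fourth}
\ddt\Big(\calW+a\calF-\io qA\Big)+\io\xi^2\leq C\calW+C_4\calD.
\end{equation}

\smallskip\noindent
\textbf{Step 6: Conclusion in cases (iii) and (iv).}
Define $\Phi$ by $\Phi''=\kappa^{-2}$ and $\Phi(0)=\Phi'(0)=0$. Since $0\leq\mu\leq\frac12$, we
have $A\leq2\teta/\kappa$ and $\Phi\geq\teta^2/(2\kappa^2)$. Hence $A^2\leq8\Phi$, and
\[
\Big|\io qA\Big|\leq\frac12\calW+C_5\io\Phi
\]
with $C_5$ independent of the data. Let $\Lambda:=\max\{C_4+1,C_5\}$ and
\[
\calZ:=\calW+a\calF-\io qA+\Lambda\io\Phi\ \geq\ \frac12\calW.
\]
Testing \eqref{heat} by $\Lambda\Phi'(\teta)$ gives
\[
\Lambda\ddt\io\Phi+\Lambda\calD=2\Lambda\io f\Phi'\xi\leq\io\xi^2+\Lambda^2\io K(\Phi')^2.
\]
We have $K(\Phi')^2\leq C(1+\teta)^p$, where $p=3-3\mu$ if $\mu<\frac12$, and $p=2$ if
$\mu=\frac12$. Adding \eqref{fourth}, we find
\begin{equation}\label{almost}
\dot\calZ+\calD\leq C\calW+C_6\io(1+\teta)^p,
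\end{equation}
with $C_6$ independent of the data.

Set $\nu:=2/(2-\mu)$ and $z:=(1+\teta)^{1/\nu}-1$. Then $z^\nu\leq\teta$ and
$\|\nabla z\|_2^2\leq\kappa_0\calD$. The Gagliardo--Nirenberg inequality
\[
\io z^{2+2\nu/d}\leq C\big(\|\nabla z\|_2^2+\|z\|_\nu^2\big)\Big(\io z^\nu\Big)^{2/d}
\]
and \eqref{energy} give
\[
\io(1+\teta)^{p_*}\leq C_7\,\calE_0^{2/d}\,\calD+C,\qquad p_*:=2-\mu+\frac2d,
\]
with $C_7$ independent of the data.

In case (iii), the condition $\mu>\mu_d$ gives $p<p_*$. By Young's inequality, the last term in
\eqref{almost} is then at most $\calD+C$. In case (iv) we have $p=p_*$, and the same bound
holds if $\calE_0\leq\calE_*:=(C_6C_7)^{-d/2}$. In both cases
$\dot\calZ\leq C\calW\leq2C\calZ$, and Gronwall's lemma completes the proof.
\end{proof}

\section{\bf Proofs of Theorems \ref{th:1} and \ref{th:2}}\label{s:5}

\begin{proof}[\textbf{Proof of Theorem \ref{th:1}}]
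Fix $s\geq6$ and suppose that $T_*<\infty$ in Proposition \ref{p:local}. In Steps 1 and 2,
constants may also depend on $s$ and $T_*$. By Proposition \ref{p:aprio}, $\|q\|_2\leq C$ on
$[0,T_*)$.

\smallskip\noindent
\emph{Step 1: boundedness and strict positivity of the temperature.}
We apply the iteration of \cite{Ali} to positive and negative powers of $\teta$. Fix a sign,
let $p\geq2$, and set $w=\teta^{\pm p/2}$. Testing \eqref{heat} by $\pm p\,\teta^{\pm p-1}$
gives
\[
\ddt\|w\|_2^2+2\kappa_0\|\nabla w\|_2^2\leq p\|q\|_2\|w\|_4^2
\leq Cp\big(\|\nabla w\|_2+\|w\|_1\big)^{9/5}\|w\|_1^{1/5}.
\]
Hence $\ddt\|w\|_2^2\leq Cp^{10}\|w\|_1^2$, with $C$ independent of $p$. Put
\[
M_p:=\max\Big\{\|\teta_0^{\pm1}\|_\infty,\ \sup_{t<T_*}\|\teta(t)^{\pm1}\|_p\Big\}.
\]
Gronwall's lemma gives $M_2<\infty$, and integration in time gives
$M_p\leq(Cp^{10})^{1/p}M_{p/2}$. The product of these factors over $p=2^j$ converges.
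Therefore
\begin{equation}\label{twosided}
0<c\leq\teta\leq C\qquad\text{in }\Omega\times[0,T_*).
\end{equation}

Thus $\teta$ is a bounded solution of a uniformly parabolic equation in divergence form, with
bounded coefficients and right-hand side in $L^\infty(0,T_*;L^2(\Omega))$. The De Giorgi--Nash
theorem \cite[Chap.~III, Thm.~10.1]{LSU} gives interior H\"older bounds for such solutions
whenever the right-hand side lies in $L^r(0,T_*;L^p)$ with $\frac1r+\frac d{2p}<1$. This
applies because $d\leq3$. As the solution is regular near $t=0$, we conclude that
$\sup_{t<T_*}\|\teta(t)\|_{C^\alpha(\Omega)}\leq C$ for some $\alpha>0$.

\smallskip\noindent
\emph{Step 2: higher derivatives.}
Let $Y:=1+\|\teta\|_{H^{s+1}}$. For $1\leq j\leq s$ we apply the Gagliardo--Nirenberg
inequality
\[
\|D^jw\|_{2(s+1)/j}\leq C\|w\|_\infty^{1-j/(s+1)}\|w\|_{H^{s+1}}^{j/(s+1)}
\]
to the difference $w$ between $\teta$ and a spatial mollification of $\teta$. By the H\"older
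bound, $\|w\|_\infty$ can be made arbitrarily small, uniformly in time. The derivatives of the
mollification are bounded by \eqref{twosided}. So, for every $\delta\in(0,1)$,
\begin{equation}\label{GN}
\|D^j\teta\|_{2(s+1)/j}\leq\delta Y^{j/(s+1)}+C_\delta.
\end{equation}

The commutator $D^s(\kappa\nabla\teta)-\kappa\nabla D^s\teta$ is a sum of products
$D^{j_1}\teta\cdots D^{j_m}\teta$ with bounded coefficients, where $1\leq j_i\leq s$ and
$\sum_ij_i=s+1$. By \eqref{GN} and H\"older's inequality, its $L^2$-norm is at most
$C\delta Y+C_\delta$. Next, the Leibniz rule, interpolation, and the compact embedding
$H^{s+1}\Subset W^{s-1,\infty}$ give
\[
\|\teta q\|_{H^{s-1}}
\leq C\big(\|\teta\|_\infty\|q\|_{H^{s-1}}+\|\teta\|_{W^{s-1,\infty}}\|q\|_2\big)
\leq C\|\dot u\|_{H^s}+\delta Y+C_\delta.
\]
We apply $D^s$ to \eqref{heat}, test by $D^s\teta$, and choose $\delta$ small. The result is
\[
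\ddt\|D^s\teta\|_2^2+cY^2\leq C\big(1+\|\dot u\|_{H^s}^2\big).
\]
On the other hand, the linear equation \eqref{mom} gives
\[
\ddt\Big(\|\dot u\|_{H^s}^2+\|\bbC^{1/2}E(u)\|_{H^s}^2\Big)\leq C\|\dot u\|_{H^s}Y.
\]
We add the two inequalities and use Young's inequality, Gronwall's lemma and Korn's
inequality. It follows that $(u,\dot u,\teta)$ is bounded in $X_s$ on $[0,T_*)$.

\smallskip\noindent
\emph{Step 3: conclusion.}
This bound and \eqref{twosided} contradict Proposition \ref{p:local}. Hence $T_*=\infty$ for
every $s$. By uniqueness the solution does not depend on $s$, so it is smooth in space, and by
\eqref{PDE} it is smooth in time as well. Estimate \eqref{growth} follows from Proposition
\ref{p:aprio}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:2}}]
We approximate the conductivity, a route to entropic solutions suggested in
\cite[Sec.~5]{Rossi}. Let $\kappa_n(\teta)=\kappa_0+\teta/n$, which satisfies \eqref{k1} with
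$\mu=1$. By truncation and mollification, choose smooth data with $\teta_{0,n}>0$ and
\[
(u_{0,n},u_{1,n},\teta_{0,n},\log\teta_{0,n})\to(u_0,u_1,\teta_0,\log\teta_0)
\quad\text{in }H^1\times L^2\times L^1\times L^1.
\]
Let $(u_n,\teta_n)$ be the smooth solutions given by Theorem \ref{th:1}, and
$\ell_n=\log\teta_n$. Constants below may depend on $T$, but not on $n$.

\smallskip\noindent
\emph{Step 1: compactness.}
We use \eqref{energy}, the integral of \eqref{entropy} over $\Omega\times(0,t)$, and the facts
$\io q_n=0$ and $\ell_n\leq\teta_n$. They give
\begin{equation}\label{unif}
\sup_{t\leq T}\big(\|u_n\|_{H^1}+\|\dot u_n\|_2+\|\teta_n\|_1+\|\ell_n\|_1\big)
+\iint_{\Omega_T}\kappa_n(\teta_n)|\nabla\ell_n|^2\leq C.
\end{equation}
In particular, $\ell_n$ is bounded in $L^2(0,T;H^1)$. Moreover,
\begin{equation}\label{ent-n}
\dot\ell_n=\kappa_0\Delta\ell_n+\tfrac1n\Delta\teta_n+\kappa_n|\nabla\ell_n|^2+q_n
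\end{equation}
is bounded in $L^1(0,T;H^{-4})$. By the Aubin--Lions lemma \cite[Cor.~4]{Simon}, these two
bounds make $(\ell_n)$ relatively compact in $L^2(\Omega_T)$. Along a subsequence,
$\ell_n\to\ell$ in $L^2(\Omega_T)$, almost everywhere, and weakly in $L^2(0,T;H^1)$. Hence
$\teta_n\to\teta:=e^\ell$ almost everywhere. We may also assume that $u_n\to u$ weakly$^*$ in
$L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;L^2)$.

\smallskip\noindent
\emph{Step 2: the temperature does not concentrate.}
We use the momentum balance, in the spirit of the pressure estimates for compressible fluids
\cite{Lions}. Drop the index $n$ from the solution, and let $\psi$ be the mean-free solution of
$\Delta\psi=\dv(\bbB^{-1}\dot u)$. By \eqref{mom},
\[
\dot\psi=r-\teta,\qquad r:=\Delta^{-1}\dv\big(\bbB^{-1}\dv\bbC E(u)\big)+\io\teta,
\]
and \eqref{unif} gives $\|\psi\|_{H^1}+\|r\|_2\leq C$ on $[0,T]$.

For $M\geq1$ let $h:=\max\{-M,\min\{\psi,M\}\}$. Then
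$\partial_t(\psi-h)=(r-\teta)\mathbf{1}_{\{|\psi|\geq M\}}$ almost everywhere. At each time the
set $\{|\psi|\geq M\}$ has measure at most $CM^{-2}$. Therefore
\begin{equation}\label{outside}
\iint_{\{|\psi|\geq M\}}\teta\leq\iint_{\{|\psi|\geq M\}}|r|
+2\sup_{t\leq T}\io|\psi-h|\leq\frac CM.
\end{equation}

To treat the complement, fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=0$ on $(-\infty,1]$ and
$\chi=1$ on $[2,\infty)$. For $N\geq1$ and $n\geq e^{2N}$, set
\[
\zeta:=\chi(\ell/N),\qquad\varphi:=N^{-1}\chi'(\ell/N)\,h.
\]
On the support of $\varphi$ we have $\kappa_n\leq\kappa_0+1$. Moreover,
\[
|\varphi|\leq\frac{CM}N,\qquad
|\nabla\varphi|\leq\frac{CM}N\big(|\nabla\ell|+|\nabla\psi|\big).
\]
We test \eqref{entropy} by $\varphi$ and use \eqref{parts} and \eqref{unif} to get
\[
\Big|\iint_{\Omega_T}\dot\zeta\,h\Big|
=\Big|\iint_{\Omega_T}\big((\bbB\dot u-\kappa_n\nabla\ell)\cdot\nabla\varphi
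+\kappa_n|\nabla\ell|^2\varphi\big)\Big|\leq\frac{CM}N.
\]
At each time, $\{\zeta\neq0\}\subset\{\teta\geq e^N\}$ has measure at most $Ce^{-N}$. Since
$\dot h=(r-\teta)\mathbf{1}_{\{|\psi|<M\}}$, an integration by parts in time gives
\begin{equation}\label{inside}
\begin{aligned}
\iint_{\{|\psi|<M\}}\zeta\,\teta
&=\iint_{\{|\psi|<M\}}\zeta\,r-\Big[\io\zeta h\Big]_0^T+\iint_{\Omega_T}\dot\zeta\,h\\
&\leq Ce^{-N/2}+CMe^{-N}+\frac{CM}N.
\end{aligned}
\end{equation}
Adding \eqref{outside} and \eqref{inside} with $M=\sqrt N$, we arrive at
\[
\sup_{n\geq e^{2N}}\iint_{\{\teta_n\geq e^{2N}\}}\teta_n\leq\frac C{\sqrt N}.
\]
The finitely many remaining $\teta_n$ are bounded functions, so $(\teta_n)$ is uniformly
integrable. By Vitali's theorem, $\teta_n\to\teta$ in $L^1(\Omega_T)$.

\smallskip\noindent
\emph{Step 3: passage to the limit.}
The convergences above give $u(0)=u_0$ and \eqref{w-mom}. The regularity required in Definition
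\ref{d:entropic} follows from \eqref{unif} and Fatou's lemma.

Now test \eqref{ent-n} by $0\leq\varphi\in C_c^\infty(\Omega\times[0,T))$. The term
$\frac1n\iint\teta_n\Delta\varphi$ tends to zero. By $\kappa_n\geq\kappa_0$ and weak lower
semicontinuity,
\[
\liminf_{n\to\infty}\iint_{\Omega_T}\kappa_n|\nabla\ell_n|^2\varphi
\geq\iint_{\Omega_T}\kappa_0|\nabla\ell|^2\varphi.
\]
All other terms are linear and converge, so \eqref{w-ent} holds. Finally, we integrate
\eqref{energy} against a nonnegative function of time and use lower semicontinuity once more.
This gives $\calE(t)\leq\calE_0$ for almost all $t\in(0,T)$.
\end{proof}

\end{document}
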